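# Fermi acceleration overcomes localization: exact ballistic expansion of an ideal Fermi gas in dynamic speckle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Static disorder can localize matter waves, whereas fluctuating disorder accelerates them. An experiment with ultracold fermions found that localization holds off this acceleration when the disorder is strong and slow. Here, we determine the outcome at long times directly from the Schrödinger equation. For a regularized isotropic speckle in two or more dimensions, we prove that the localized fraction vanishes at every disorder strength and every nonzero decorrelation rate. The energy grows as $t^{2/5}$ and the expansion is exactly ballistic, which excludes asymptotic hyper transport. We obtain the expansion speed and the limiting cloud profile in closed form.

---

How fast particles spread through a random medium is one of the oldest questions of transport theory. The answer is usually summarized by the exponent $\alpha$ with which the position variance grows, $\sigma^2(t)\sim t^\alpha$. In a static medium, Anderson localization can bring $\alpha$ down to zero [1]. A fluctuating medium instead supplies energy, as Fermi noticed in the context of cosmic rays [2]. Such acceleration has been realized with cold atoms [3] and with light, where it produced faster-than-ballistic spreading, or hyper transport [4].

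Barbosa *et al.* [5] set the two effects against each other by releasing an ideal Fermi gas into a speckle potential with decorrelation rate $1/\tau_c$. In weak disorder, $\alpha$ rose from 1 toward 2 with the rate. In strong disorder, $\alpha$ stayed near 1 and the extrapolated localized fraction $f_{\rm loc}$ stayed positive up to $1/\tau_c\approx1\,\mathrm{ms}^{-1}$. Since the observation time was finite, two questions remain. Does localization protect part of the gas permanently below some rate? And, as those authors ask, is the asymptotic exponent 2, or is hyper transport possible?

For smooth disorder in dimension $d\ge2$, Fokker–Planck and random-walk approximations predict $\sigma^2\sim t^2$ and $\langle v^2\rangle\sim t^{2/5}$ [6,7], after an earlier prediction of $\alpha=9/4$ [8]. Within such approximations, Bezuglyy *et al.* obtained the velocity distribution and the prefactors [9]. For a gas of moving scatterers, D'Alessio and Krapivsky found a coupling-independent expansion speed and, for hard spheres, profiles of hyperbolic-secant type [10]. These treatments omit interference, so they cannot decide the competition with localization.

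Rigorous results concern other settings. Noise that is white in time gives $\alpha=3$ [11]. On a lattice, where acceleration is impossible, Markovian noise gives diffusion even on top of localizing disorder [12]. Energy growth is known on a circle at small coupling [13]. Closest to the present problem, Soret and De Bièvre proved the exponent $2/5$ for a classical Markov-chain model without recollisions, for $d>5$ and large initial speed [14]. To our knowledge, neither predicted law has been proved for the Schrödinger equation.

Here, we prove both laws for every $d\ge2$, together with their constants and limiting distributions. We take no weak-coupling, semiclassical or white-noise limit, and the atoms may start in localized states.

Each orbital of the gas evolves under $H(t)=p^2/2m+V(x,t)$ on $\mathbb R^d$. We model the speckle by

$$
\mathcal E=\zeta_1*\xi,\qquad V=V_0\,\zeta_2*\min(|\mathcal E|^2,I_{\max}).\tag{1}
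$$

Here $\xi$ is complex Gaussian white noise in space and time, and $V_0\ne0$. The kernels $\zeta_1$ and $\zeta_2\ge0$ are nonzero, smooth, compactly supported in space and time, and radial in $x$. Thus $\mathcal E$ is a Gaussian light field of arbitrary correlation length and time. The cap $I_{\max}>0$ and the blur $\zeta_2$ make $V$ and its derivatives bounded. The cap may be arbitrarily high and the blur arbitrarily narrow.

The normalized initial state may depend on the potential at times $t\le0$ and on independent randomness. We require only that its averaged position and momentum moments be finite. This includes the one-body density matrix of a harmonically trapped Fermi gas, as well as localized eigenstates of $H(0)$ with such moments. We write $\langle\cdot\rangle_t$ for the combined quantum and disorder average.

With $\mathcal C(x,t)$ the covariance of $V$ and $e$ a unit vector, define the positive constants

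$$
a=-\int_{\mathbb R}\Delta\mathcal C(se,0)\,ds,\qquad b=-\int_{\mathbb R}\partial_t^2\mathcal C(se,0)\,ds.\tag{2}
$$

**Theorem.** *For $d\ge2$ and every potential (1), the following hold as $t\to\infty$.*

*(i) With $v=p/m$, the variable $2m^2|v|^5/(25bt)$ converges in distribution, with all moments, to the Gamma law of shape $d/5$. In particular,*

$$
\langle v^2\rangle_t\simeq\frac{\Gamma((d+2)/5)}{\Gamma(d/5)}\Big(\frac{25\,b\,t}{2m^2}\Big)^{2/5}.\tag{3}
$$

*(ii) The variance of the averaged cloud along any axis obeys*

$$
\sigma^2(t)/t^2\to u^2=5b/a.\tag{4}
$$

*Moreover, $x/t$ converges in distribution, with all moments, and*

$$
\langle e^{i\kappa\cdot x/t}\rangle_t\to\Big[\cosh\big(\sqrt{5/d}\;u|\kappa|\big)\Big]^{-d/5}.\tag{5}
$$

*(iii) The mean fraction of atoms in any ball of radius $o(t)$ tends to zero. Hence $f_{\rm loc}=0$.*

The speed $u$ does not depend on $V_0$, $m$ or $\hbar$, and is proportional to $1/\tau_c$. A covariance $\propto e^{-x^2/\eta^2-t^2/\tau_c^2}$, which Eq. (1) approximates arbitrarily well, gives

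$$
u=\sqrt{\frac5{d-1}}\;\frac{\eta}{\tau_c}.\tag{6}
$$

For $d=2$, Eq. (4) agrees with the classical Fokker–Planck value of Ref. [9]. For $d=3$ it is larger by $3/2$. The difference arises because Eq. (45) of that preprint uses the angular relaxation rate $3\mathcal D$, whereas its Eq. (44) gives $2\mathcal D$.

The proof is in the Supplemental Material and has three ingredients. First, a fast atom is only weakly scattered during a fixed time, however strong the disorder. Second, an exact expansion in temporary interruptions of the potential shows that the memory of a fast atom is negligible. Third, an ergodic argument shows that no fraction of the gas stays at bounded momentum. The last step is nonperturbative and covers the energies at which localization occurs.

In this model there is therefore no critical decorrelation rate, and both stabilization by localization and hyper transport can only be transient. This does not contradict the finite-time plateau of Ref. [5], or its attribution to interference, because the theorem gives no rate of convergence. The model also differs from that experiment, which had elongated speckle grains and transverse confinement. Neither is covered here.

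We have established the long-time transport law of matter waves in smooth dynamic speckle. Equations (4) and (5) offer tests without fitted parameters, for example with a planar gas. The final expansion speed should be independent of the speckle power, and the profile along an axis should have excess kurtosis $10/d$. An interesting next step is to determine how long localization can delay this regime.

---

# Supplemental Material

## 1. Model details and phase-space estimates

We set $\hbar=m=1$ and choose the time unit so that $\zeta_1,\zeta_2$ vanish for $|t|>1/16$. The disorder average is $\mathbb E$. In Secs. 1–4 we subtract $\mathbb EV$, which changes only a global phase. Up to Eq. (S14) we use only three properties.

- **(A1)** The law of $V$ is invariant under space-time translations and under $O(d)$.
- **(A2)** $V$ and each of its derivatives are bounded by deterministic constants.
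- **(A3)** The restrictions of $V$ to two sets are independent if their spatial projections are at least some fixed distance $\ell$ apart, or their time projections are at least $1/4$ apart.

The spectral density of the speckle is continuous, nonnegative, radial in the wave vector $\kappa$, and nonzero. Up to a positive factor, $a$ and $b$ are its integrals against $|\kappa|^2$ and $\omega^2$ over $\kappa\perp e$ and all frequencies $\omega$. Hence $a,b>0$ for $d\ge2$.

We write

$$
r=|p|,\quad \varrho=(1+r^2)^{1/2},\quad X=1+|x|,\quad\Lambda=|x|+\varrho^5,\quad\delta=\tfrac14 .
$$

The symbol class $S^\mu$ consists of smooth $f(p)$ with $|\partial^\beta f|\le C_\beta\varrho^{\mu-|\beta|}$. Constants are deterministic and independent of the momentum and the total time.

**Coherent states.** Let $g_z$, $z=(x,p)$, be Gaussian coherent states, with $dz$ normalized by $\int|g_z\rangle\langle g_z|\,dz=1$. A *weight* is a function $h\ge0$ with $h(z)\le C(1+|z-z'|)^Ch(z')$. We write $B=\mathcal O(h)$ if

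$$
|\langle g_{z'},Bg_z\rangle|\le C_N\,h(z)(1+|z-z'|)^{-N}\quad\text{for all }N .
$$

We also set $[h]_t=\mathbb E\int h(z)|\langle g_z,\psi(t)\rangle|^2dz$. This is an average over a probability measure, so Hölder's inequality applies. We use three standard rules [15].

**(R1)** Adjoints preserve $\mathcal O(h)$, and $\mathcal O(h)\mathcal O(h')=\mathcal O(hh')$. If $B=\mathcal O(h)$, then $|\langle\psi,B\psi\rangle|\le C\int h|\langle g_z,\psi\rangle|^2dz$. These follow from the resolution of the identity and Schur's test.

**(R2)** For $f\in S^\mu$ we have $f(p)=\mathcal O(\varrho^\mu)$ and $[f(p),\mathcal O(h)]=\mathcal O(\varrho^{\mu-1}h)$. Also $[x,\mathcal O(h)]=\mathcal O(h)$. Indeed, $x$ and $f(p)$ act on $g_z$ as their values at $z$, up to wave packets of size $1$ and $\varrho^{\mu-1}$ that decay rapidly away from $z$.

**(R3)** Let $U$ be the propagator over a bounded interval $[0,T]$ for the potential $W=\chi(t)V$, with $\chi$ smooth. Let $U_0$ be the free propagator. Then $G=U_0(-T)U$ is $\mathcal O(1)$. Indeed, $i\partial_tG=W(x+tp,t)G$, so (A2) and Duhamel's formula bound all iterated commutators of $G$ with $x$ and $p$. Each commutator gains one power of $|z-z'|$.

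Free motion carries $g_z$ to a Gaussian centered at $(x+tp,p)$. Hence, for $h=\Lambda^s\varrho^{s'}$, any evolution as in (R3) changes $[h]$ by at most a constant factor.

**Covariant operators.** A random operator is *covariant* if translating the disorder in space conjugates it by that translation. Following Ref. [16], set

$$
\|B\|_\square^2=\mathbb E\|B1_\square\|_{\rm HS}^2,
$$

where $\square$ is a unit cube. Summing over cubes and using stationarity gives $\|B^*\|_\square=\|B\|_\square$. Multiplication by a covariant unitary on either side therefore preserves this norm. Also, $\|f(p)\|_\square^2=(2\pi)^{-d}\int|f|^2dp$.

## 2. Fermi acceleration in a finite time window

Under $W=\chi V$, a plane wave evolves into $e^{i(p\cdot x-p^2t/2)}\phi(x,t)$. The field $\phi$ is stationary in $x$ and solves

$$
i\partial_t\phi=(w+W)\phi,\qquad\phi(\cdot,0)=1,\qquad q=-i\nabla,\quad w=p\cdot q+q^2/2 .
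$$

This evolution is unitary in the norm $\|\phi\|^2=\mathbb E|\phi(0,t)|^2$. The operators $q$ and $w$ measure the momentum and energy transfer. Let $\pi_p$ be the spectral measure of $q$ in $\phi(T)$. Plancherel's identity for stationary fields gives, for deterministic $\psi$,

$$
\mathbb E\,U^*f(p)U=(Kf)(p):=\int f(p+q)\,\pi_p(dq),\qquad
\mathbb E\|(G-1)\psi\|^2=\int|\hat\psi(p)|^2\|\phi(T)-1\|^2dp.\tag{S1}
$$

For integrable, bounded $f\ge0$, the identity $\|f^{1/2}U\|_\square=\|f^{1/2}\|_\square$ reads

$$
\int Kf\,dp=\int f\,dp.\tag{S2}
$$

We call $\chi$ a *window* if it vanishes near $0$ and $T$. For a window, put

$$
a_\chi=a\!\int\!\chi^2,\qquad b_\chi=b\!\int\!\chi^2+\int_{\mathbb R}\mathcal C(se,0)\,ds\int\!\chi'^2 .
$$

**Lemma 1.** *For $r\ge1$ and smooth $\chi$, $\|\phi(T)-1\|\le Cr^{-1/2}$. For a window, every $n\ge1$ and every $\varepsilon>0$,*

$$
\int(|q|^n+|w|^n)\,d\pi_p=O(r^{-1+\varepsilon}),\tag{S3}
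$$

$$
\int q^2d\pi_p=\frac{a_\chi}r+O(r^{-3/2+\varepsilon}),\qquad\int w^2d\pi_p=\frac{b_\chi}r+O(r^{-3/2+\varepsilon}).\tag{S4}
$$

*Proof.* A tilde denotes the moving frame, $\tilde\phi(x,t)=\phi(x+pt,t)$, in which $i\partial_t\tilde\phi=(q^2/2+\tilde W)\tilde\phi$. The first Born term is

$$
\tilde\phi_1(t)=-i\int_0^te^{i(t-s)\Delta/2}\,\tilde W(s)\,ds .
$$

For bounded $\tau$, the operator $e^{i\tau\Delta/2}(1-\Delta)^{-d-1}$ has a convolution kernel bounded by $C(1+|y|)^{-d-1}$. Thus $\tilde\phi_1$ and its spatial derivatives are deterministically bounded.

At fixed convolution variable $y$, divide the $s$ integral into $O(r)$ intervals of length at most $\ell/r$, all but the last of exactly this length. The pieces are centered and bounded by $Cr^{-1}(1+|y|)^{-d-1}$. By (A3), the even pieces are mutually independent, and so are the odd ones. Computing fourth moments and integrating over $y$ gives

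$$
\mathbb E|\tilde\phi_1|^4+\mathbb E|\nabla\tilde\phi_1|^4\le Cr^{-2}.
$$

The Rytov ansatz $e^{\tilde\phi_1}$ solves the equation for $\tilde\phi$ up to the source $\frac12(\nabla\tilde\phi_1)^2e^{\tilde\phi_1}$, whose norm is $O(1/r)$. Duhamel's formula and expansion of the exponential yield

$$
\|\phi_1\|\le Cr^{-1/2},\qquad\|\phi-1-\phi_1\|\le C/r.\tag{S5}
$$

This proves the first claim.

Differentiating the equation in $x$ bounds every $\|q^\beta\phi\|$ uniformly in $p$. For a window, differentiating in $t$ likewise bounds every $\|\partial_t^n\phi\|$, since $\phi=1$ near $t=0$. Near $T$ we have $(i\partial_t)^n\phi=w^n\phi$. Hence all moments of $q$ and $w$ are bounded uniformly in $p$, both for $\phi(T)$ and for $\phi_1(T)$.

Now $\pi_p(q\ne0)\le\|\phi(T)-1\|^2\le C/r$, so Hölder's inequality gives (S3). Interpolating (S5) with the uniform bounds shows that $q\phi(T)$ and $w\phi(T)$ differ from $q\phi_1(T)$ and $w\phi_1(T)$ by $O(r^{-1+\varepsilon})$.

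Up to phases, the latter are Born terms with sources $F=\nabla W$ and $F=\partial_tW$. With $\mathcal C^F_{s,s'}(x)=\mathbb E\,F(x,s)\cdot F(0,s')$, their squared norms are

$$
\iint\big[e^{-i(s-s')\Delta/2}\mathcal C^F_{s,s'}\big]\big((s-s')p\big)\,ds\,ds'
=\frac1r\int ds\int_{\mathbb R}\mathcal C^F_{s,s}(ye)\,dy+O(r^{-2}).
$$

Here we substituted $y=r(s-s')$ and used that the bracket is a Schwartz function of position, smooth in $s,s'$. The equal-time covariances are $-\chi^2\Delta\mathcal C$ and $\chi'^2\mathcal C-\chi^2\partial_t^2\mathcal C$; the mixed terms cancel by stationarity. This gives (S4). ∎

The first claim has a useful consequence for individual realizations. Define the bounded random weight $\theta$ by

$$
\theta(z)^2=\int(1+|z-z'|)^{-2d-1}\|(G-1)g_{z'}\|\,dz' .
$$

Expanding $g_z$ in coherent states shows that $\|(G-1)g_z\|\le C\theta(z)^2$. We take the geometric mean of this bound and (R3), and estimate $\mathbb E\theta^2$ by (S1) and Lemma 1. The result is

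$$
G-1=\mathcal O(\theta),\qquad\mathbb E\,\theta(z)\le C\varrho^{-\delta}.\tag{S6}
$$

Let $S_l^\mu\subset S^\mu$ consist of radial functions times a fixed spherical harmonic of degree $l$.

**Lemma 2.** *For a window and $f\in S_l^\mu$,*

$$
K\varrho^\mu-\varrho^\mu\in\frac{b_\chi}2\,\mu(\mu+d-5)\,\varrho^{\mu-5}+S^{\mu-5-\delta},\tag{S7}
$$

$$
Kf-f\in-a_\chi\frac{l(l+d-2)}{2(d-1)}\,\varrho^{-3}f+S_l^{\mu-3-\delta}.\tag{S8}
$$

*Proof. Step 1: derivatives.* Extend $W$ by zero beyond $T$. For momentum $\lambda p$ with $\lambda\in[1/2,2]$, the function $s\mapsto\tilde\phi(s/\lambda)$ evolves under

$$
\lambda^{-1}\big[q^2/2+W(x+ps,s/\lambda)\big].
$$

All $\lambda$ and $x$ derivatives of the coefficients are bounded uniformly in $p$. By Duhamel's formula, so are all $\lambda$ derivatives of the solution at $s=2T$, in every Sobolev norm. Its spectral measure is $\pi_{\lambda p}$. Consequently $(r\partial_r)^NKf=O(r^\mu)$ for all $N$, and $w_n(r)=\int w^nd\pi_p$ obeys symbol estimates of order $n$ for $r\ge1$.

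By isotropy and Schur's lemma, $K$ preserves the spherical harmonic. Also, $Kf$ is smooth everywhere, because (R1)–(R3) bound its iterated commutators with $x$. Thus $Kf\in S_l^\mu$.

A symbol of any order that is $O(r^s)$ belongs to $S^{s+\varepsilon}$ for all $\varepsilon>0$, by interpolation of derivatives on dyadic shells. It therefore suffices to estimate the remainders in (S7) and (S8) pointwise. By the same fact, $w_n\in S^{-1+\varepsilon}$ and $w_2-b_\chi/r\in S^{-3/2+\varepsilon}$ for $r\ge1$.

*Step 2: the mean energy gain.* The drift $w_1$ is too small to be read off from (S5). As in classical energy diffusion [17], we obtain it from the invariance (S2). With $E=r^2/2$, so that $dp\propto r^{d-2}dE$, set

$$
J_N(E)=\sum_{n=1}^N\frac1{n!}(-\partial_E)^{n-1}\big(r^{d-2}w_n\big).
$$

Let $F(E)$ decrease from 1 to 0, with $-F'$ a fixed even bump rescaled to width $E_0^{1/4}$ and centered at a large energy $E_0$. Insert $F$ in (S2) and expand $F(E+w)$ to order $N$.

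For $E\le2E_0$, the remainder is $O(E_0^{-(N+1)/4})$. For $E>2E_0$, it is at most $\pi_p(|w|>E/4)$, which decays faster than any power of $E$. After integration by parts, $\int J_NF'\,dE$ is therefore smaller than any prescribed power of $1/E_0$ if $N$ is large enough.

The bump is even and $\partial_E^2J_N=O(r^{d-7+\varepsilon})$. It follows that $J_N=O(r^{d-6+\varepsilon})$ at $E_0$. The terms with $n\ge3$ are $O(r^{d-7+\varepsilon})$, so

$$
w_1=\tfrac12r^{2-d}\partial_E(r^{d-2}w_2)+O(r^{-4+\varepsilon})=\frac{(d-3)b_\chi}{2r^3}+O(r^{-7/2+\varepsilon}).
$$

*Step 3: Taylor expansions.* Expanding $\varrho^\mu=(1+2E)^{\mu/2}$ in $w$ and using (S3) gives

$$
K\varrho^\mu-\varrho^\mu=\mu\varrho^{\mu-2}w_1+\tfrac12\mu(\mu-2)\varrho^{\mu-4}w_2+O(r^{\mu-6}),
$$

which proves (S7).

The measure $\pi_p$ is invariant under orthogonal maps fixing $p$. With $\hat p=p/r$ and $\hat p\cdot q=(w-q^2/2)/r$, this implies

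$$
\int q\,d\pi_p=-\frac{a_\chi\hat p}{2r^2}+O(r^{-5/2+\varepsilon}),\qquad
\int q\otimes q\,d\pi_p=\frac{a_\chi(1-\hat p\otimes\hat p)}{(d-1)r}+O(r^{-3/2+\varepsilon}).
$$

In the second-order expansion of $f(p+q)$, the radial derivatives cancel. What remains is

$$
Kf-f=\frac{a_\chi}{2(d-1)r^3}\,\Delta_{\mathbb S^{d-1}}f+O(r^{\mu-7/2+\varepsilon}),
$$

which proves (S8). ∎

## 3. Memory of the disorder

The actual potential is never switched off, so the atom is correlated with it. We reduce the dynamics to windows by an exact expansion, similar in structure to the transfer-tensor method [18].

Fix a smooth even function $c(t)$ that is 0 for $|t|\le1/8$ and 1 for $|t|\ge1/4$. A *cut* at the integer $n$ multiplies $V$ by $c(t-n)$. By (A3), the evolutions before and after a cut are independent. Let $\langle A\rangle_n^c$ be the average at time $n$ with a cut at $n$ only.

For an integer $T\ge1$ and $J\subset\{1,\dots,T-1\}$, let $U_{T,J}$ be the propagator on $[0,T]$ for the window with cuts at $J\cup\{0,T\}$. For a fixed $M\ge2$, define

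$$
\Psi_TA=\sum_J(-1)^{|J|}\,\mathbb E\,U_{T,J}^*AU_{T,J},\qquad\mathcal L=\sum_{T=1}^M\Psi_T-1 .
$$

For these windows, $\int\chi^2=T-(|J|+1)\int(1-c^2)$ and $\int\chi'^2=(|J|+1)\int c'^2$. Write $\sum'$ for the signed sum over $T$ and $J$. The binomial theorem gives

$$
{\sum}'1={\sum}'T={\sum}'\!\int\!\chi^2=1,\qquad{\sum}'\!\int\!\chi'^2=0.\tag{S9}
$$

The heating caused by the cuts thus cancels. In particular, **(S7) and (S8) hold for $\mathcal L$ in place of $K-1$, with constants $a$ and $b$.**

Write $x_e=e\cdot x$ and $p_e=e\cdot p$. For an integer $\nu\ge1$, an observable has *degree $\nu$* if it is a linear combination of $x_e^\nu$ and of terms $x_e^jf(p)$ with $j\le\nu-1$ and $f\in S^{5(\nu-j)}$. For the propagators in (R3),

$$
U^*x_e^jfU=(x_e+Tp_e+R)^j\,G^*fG,\qquad R=G^*[x_e+Tp_e,\,G-1]=\mathcal O(\theta).\tag{S10}
$$

By (R2), $G^*fG-f=\mathcal O(\varrho^{\mu-1})$ for $f\in S^\mu$, and this difference vanishes for $f=1$. Every $A$ of degree $\nu$ therefore satisfies

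$$
U^*AU-A=\mathcal O(\Lambda^{\nu-1/5}).\tag{S11}
$$

Let $Q_s(t)=\sup_{0\le t'\le t}[\Lambda^s]_{t'}$, which is finite by Sec. 1.

**Lemma 3.** *If $A$ has degree $\nu$ and $M=40\nu+9$, then*

$$
\Big|\langle A\rangle_t-\sum_{1\le n\le t}\langle\mathcal LA\rangle^c_n\Big|\le CQ_{\nu-1/5}(t)+C\sum_{1\le n\le t}[\Lambda^{\nu-1}\varrho^{-1}]_n .
$$

*Proof.* Let $\mathsf C_i$ denote the insertion of a cut at $i$. For $n>M$, apply to $\langle A\rangle_n^c$ the identity

$$
1=\sum_{T=1}^M\mathsf C_{n-T}\prod_{i=n-T+1}^{n-1}(1-\mathsf C_i)+\prod_{i=n-M}^{n-1}(1-\mathsf C_i).
$$

Independence across the cut at $n-T$ and stationarity give

$$
\langle A\rangle_n^c=\sum_{T=1}^M\langle\Psi_TA\rangle_{n-T}^c+\mathrm{Rem}_n .
$$

To bound the remainder, use the interaction picture based at $t_0=n-M-1/2$. Let $G_i$ and $G_i^c$ be the propagators on the block $[i-1/2,i+1/2]$ without and with a cut. The factor $1-\mathsf C_i$ acts on observables as

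$$
\mathcal D_iB=G_i^*BG_i-G_i^{c*}BG_i^c=(G_i-G_i^c)^*BG_i+G_i^{c*}B(G_i-G_i^c).
$$

The proof of (S6) gives $G_i-G_i^c=\mathcal O(\theta_i)$. Here $\theta_i$ is bounded, depends only on the potential in block $i$, and has mean at most $C\varrho^{-\delta}$. So $\mathcal D_i$ maps $\mathcal O(h)$ to $\mathcal O(h\theta_i)$ in every realization.

The innermost map $\mathcal D_{n-1}$ acts on $A$ evolved through the final half block. The result is $\mathcal O(\Lambda^{\nu-1}\varrho^{5\nu})$. For terms with $j\le\nu-1$, this follows directly from (S10). For $x_e^\nu$, it holds because $(x_e+Tp_e)^\nu$, with $T=M+1/2$, cancels in the difference. Hence

$$
|\mathrm{Rem}_n|\le C\,\mathbb E\int\Lambda^{\nu-1}\varrho^{5\nu}\prod_{i=n-M}^{n-2}\theta_i(z)\;|\langle g_z,\psi(t_0)\rangle|^2dz .
$$

Keep the $20\nu+4$ factors with $i=n-M+1,\,n-M+3,\dots,n-2$, and bound the others by constants. By (A3), the retained factors are independent of one another and of $\psi(t_0)$. Their averages supply $\varrho^{-5\nu-1}$, so

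$$
|\mathrm{Rem}_n|\le C[\Lambda^{\nu-1}\varrho^{-1}]_n .
$$

Now put $B_1=\Psi_1A-A$ and $B_T=\Psi_TA$ for $T\ge2$. Then $\sum_TB_T=\mathcal LA$ and

$$
\langle A\rangle_n^c-\langle A\rangle_{n-1}^c=\sum_T\langle B_T\rangle_{n-T}^c+\mathrm{Rem}_n .
$$

Each $B_T$ is $\mathcal O(\Lambda^{\nu-1/5})$ by (S11), since the signs in $\Psi_T$ sum to zero for $T\ge2$. Sum over $n$. Shifting the indices leaves boundedly many terms of size $Q_{\nu-1/5}(t)\ge1$. By (S11), removing the last cut and passing to noninteger $t$ cost no more. ∎

## 4. Determination of the cloud variance and profile

We compute the averages of $A_{j,k}=x_e^j\varrho^{5k}$, which has degree $\nu=j+k$. For $f\in S^\mu$ and $j\ge1$, expand (S10) in powers of $x_e$ and use (S6), (S9) and $Kf-f=\mathcal O(\varrho^{\mu-1})$. This gives

$$
\mathcal L(x_e^jf)=x_e^j\,\mathcal Lf+jx_e^{j-1}p_ef+\mathcal O\Big(X^{j-1}\varrho^{\mu-\delta}+\sum_{i=2}^jX^{j-i}\varrho^{\mu+i}\Big).
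$$

We remove the direction-dependent terms by the method of perturbed test functions [19]. For $l\ge1$, the leading coefficient in (S8) is nonzero. Inverting it repeatedly gains a factor $\varrho^{-\delta}$ at each step. After finitely many steps we obtain $f_1\in S_1^{5k+4}$ and $f_2\in S_2^{5k+8}$ with

$$
\mathcal Lf_1+p_e\varrho^{5k}\in S^{5k-\delta},\qquad f_1-\tfrac2a\,p_e\varrho^{5k+3}\in S^{5k+4-\delta},
$$

$$
\mathcal Lf_2+\tfrac2a\,(p_e^2-r^2/d)\,\varrho^{5k+3}\in S^{5k+5-\delta}.
$$

Define

$$
\tilde A_{j,k}=A_{j,k}+jx_e^{j-1}f_1+j(j-1)x_e^{j-2}f_2 .
$$

This observable has degree $\nu$ and differs from $A_{j,k}$ by $\mathcal O(\Lambda^{\nu-1/5})$. In $\mathcal L\tilde A_{j,k}$, the corrector $f_1$ cancels the term $jx_e^{j-1}p_e\varrho^{5k}$, and $f_2$ replaces $p_ef_1$ by its angular average. Therefore

$$
\mathcal L\tilde A_{j,k}=\beta_kA_{j,k-1}+\gamma_jA_{j-2,k+1}+\mathcal O(\Lambda^{\nu-1}\varrho^{-\delta}),\tag{S12}
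$$

$$
\beta_k=\frac{5b}2\,k(5k+d-5),\qquad\gamma_j=\frac{2j(j-1)}{ad}.
$$

To check the error, note that every omitted term is $\mathcal O(X^s\varrho^{s'})$ with $s\le\nu-1$ and $5s+s'\le5(\nu-1)-\delta$. No term with $s=\nu$ occurs, because $\mathcal L1=0$.

Insert (S12) in Lemma 3 and remove the cuts by (S11). For $t\ge1$,

$$
\langle A_{j,k}\rangle_t=\sum_{n\le t}\big(\beta_k\langle A_{j,k-1}\rangle_n+\gamma_j\langle A_{j-2,k+1}\rangle_n\big)
+O\Big(Q_{\nu-1/5}(t)+\sum_{n\le t}[\Lambda^{\nu-1}\varrho^{-\delta}]_n\Big).\tag{S13}
$$

**Upper bounds.** The argument for (R2) gives $\langle A_{j,k}\rangle_t=[x_e^j\varrho^{5k}]_t+O([\Lambda^{\nu-1/5}]_t)$. For even $\nu$ we have $\Lambda^\nu\le C(\varrho^{5\nu}+\sum_ix_i^\nu)$. Equation (S13) and Hölder's inequality then imply

$$
Q_\nu\le C\big(tQ_{\nu-1}+Q_{\nu-1/5}\big)\le C\big(tQ_\nu^{1-1/\nu}+Q_\nu^{1-1/(5\nu)}\big).
$$

Consequently, for every $s\ge0$,

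$$
Q_s(t)\le C_st^s.\tag{S14}
$$

This already excludes $\alpha>2$ for every nonconstant potential satisfying (A1)–(A3).

**Limits.** Section 5 proves, without using Secs. 2–4, that the speckle (1) satisfies

$$
\frac1t\sum_{n\le t}[\varrho^{-2\delta}]_n\to0.\tag{S15}
$$

By Cauchy–Schwarz and (S14), the error in (S13) is then $o(t^\nu)$. Induction on $\nu$ shows that the limits $m_{j,k}=\lim t^{-j-k}\langle A_{j,k}\rangle_t$ exist and obey

$$
(j+k)\,m_{j,k}=\beta_km_{j,k-1}+\gamma_jm_{j-2,k+1},\qquad m_{0,0}=1.\tag{S16}
$$

For $j=0$, the solution is $m_{0,k}=(25b/2)^k\,\Gamma(k+d/5)/\Gamma(d/5)$. The Gamma law is determined by its moments, and $0\le\varrho-r\le1$. This proves part (i). Next, $m_{1,0}=0$ and $m_{2,0}=\gamma_2\beta_1/2=5b/a$, which is Eq. (4).

To identify the profile, let $Z$ be the squared Bessel process

$$
dZ=\tfrac{2d}5\,dt+2\sqrt Z\,dB,\qquad Z_0=0 .
$$

Let $Y_t=5\sqrt{b/(ad)}\int_0^t\sqrt Z\,dB'$, where $B$ and $B'$ are independent Brownian motions. Itô's formula and (S16) give $\mathbb E\,Y_t^j(25bZ_t/4)^k=m_{j,k}t^{j+k}$. The Cameron–Martin formula [20] states that

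$$
\mathbb E\exp\Big(-\frac{\lambda^2}2\int_0^1Z\,dt\Big)=(\cosh\lambda)^{-d/5}.
$$

Conditioning on $Z$ thus yields $\mathbb E\,e^{i\kappa Y_1}=[\cosh(5\kappa\sqrt{b/(ad)})]^{-d/5}$.

This function is analytic near zero, so the moments $m_{j,0}$ determine the law. Since $e$ is arbitrary, the Cramér–Wold theorem proves part (ii). The right side of Eq. (5) is integrable, so the limit has a bounded density. Part (iii) follows.

## 5. Localized fraction

It remains to prove (S15), which says that no fraction of the gas stays at bounded momentum. The strategy of excluding invariant operators goes back to Pillet's work on Markovian potentials [21]. We now use $V$ as given in Eq. (1), without subtracting its mean.

**Lemma 4.** *If $f$ is continuous and compactly supported, then $N^{-1}\sum_{n=1}^N\langle f(p)\rangle_n\to0$.*

*Proof. Step 1: an invariant operator.* Let $\vartheta$ shift the noise by one time unit. The map $B\mapsto U(1,0)^*(B\circ\vartheta)U(1,0)$ is unitary on the Hilbert space defined by $\|\cdot\|_\square$. By von Neumann's ergodic theorem, the forward and backward averages

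$$
B_N^\pm=\frac1N\sum_{n=1}^NU(\pm n,0)^*f(p)\,U(\pm n,0)
$$

converge in this norm to the same invariant element $B$. They are uniformly bounded operators, so a subsequence converges strongly almost surely. Thus $B$ is a bounded covariant operator.

Since $B$ is the limit of both averages, it is determined by $V$ at times $t\ge0$, and also by $V$ at times $t\le0$. Put $B_\pm=B\circ\vartheta^{\pm1}$. Then $B_+$ depends only on the noise at $t\ge7/8$, and $B_-$ only on the noise at $t\le-7/8$. Invariance gives

$$
B_-=U(1,-1)^*B_+U(1,-1)\quad\text{almost surely}.\tag{S17}
$$

*Step 2: varying the field in between.* Split $\mathcal E=\mathcal E_{\rm out}+\mathcal E_{\rm in}$, where $\mathcal E_{\rm in}$ is generated by the noise in $|t|<1/2$. Fix a typical outer noise, which fixes $B_\pm$. Then (S17) holds for almost every $\mathcal E_{\rm in}$.

Locally uniform convergence of the field gives bounded pointwise convergence of $V$. By Duhamel's formula, $U$ and $U^*$ then converge strongly. So (S17) holds on the whole topological support of the law of $\mathcal E_{\rm in}$.

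The support of a centered Gaussian measure contains its Cameron–Martin space [22]. We may therefore take $\mathcal E_{\rm in}=\varepsilon\,\zeta_1*\xi_0$ for any real $\varepsilon$. Here $\xi_0$ is smooth, compactly supported within $|t|<1/8$, and chosen so that $\zeta_1*\xi_0\ne0$.

The inner and outer fields now have disjoint supports. For small $\varepsilon$, the potential is $V_{\rm out}+\varepsilon^2V_1$, where $V_1=V_0\,\zeta_2*|\zeta_1*\xi_0|^2$. The term $V_1$ is supported in $|t|\le1/4$, and $V_{\rm out}$ vanishes for $|t|<3/8$. Equation (S17) becomes

$$
\bar B_-=G_\varepsilon^*\bar B_+G_\varepsilon,\qquad\bar B_\pm=U_{\rm out}(\pm1,0)^*B_\pm U_{\rm out}(\pm1,0),
$$

where, in operator norm,

$$
G_\varepsilon=1-i\varepsilon^2\int V_1(x+tp,t)\,dt+O(\varepsilon^4).
$$

*Step 3: the invariant operator vanishes.* At $\varepsilon=0$ we find $\bar B_-=\bar B_+$. These operators depend on the noise at $t\le-1/2$ and at $t\ge1/2$, respectively. They are thus equal and independent, hence deterministic. A deterministic covariant operator commutes with translations, so it is a bounded function $F(p)$.

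At order $\varepsilon^2$, $F(p)$ commutes with $\int V_1(x+tp,t)\,dt$. In momentum space this reads

$$
\hat V_1\big(p-p',\tfrac12(p^2-p'^2)\big)\,\big[F(p)-F(p')\big]=0\quad\text{for almost all }p,p' ,
$$

where $\hat V_1$ is the space-time Fourier transform. It is continuous, and it is nonzero at the origin because $V_1$ has one sign. Hence $F$ is locally constant almost everywhere, and therefore constant.

It follows that $B$ is a multiple of the identity. Since $\|B\|_\square<\infty$, we conclude that $B=0$.

Thus $\|B_N^+\|_\square\to0$. With the uniform operator bound, this gives $\|B_N^+\psi(0)\|\to0$ in probability, even when $\psi(0)$ depends on the disorder. Bounded convergence completes the proof. ∎

By uniform approximation, Lemma 4 extends to continuous $f$ vanishing at infinity. The quantity $[\varrho^{-2\delta}]_n$ equals $\langle f(p)\rangle_n$ for such an $f$, namely a Gaussian smoothing of $\varrho^{-2\delta}$. This proves (S15) and completes the proof of the Theorem.
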